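# A proof of the instability of AdS for the Einstein–massless Vlasov system in Gevrey topologies and in almost optimal time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Moschidis proved that Anti-de Sitter spacetime is unstable as a solution of the spherically symmetric Einstein–massless Vlasov system. His perturbations are small in a scale invariant norm of low regularity, but the corresponding Vlasov fields are unbounded in $L^\infty$.

We prove that black holes also form from data which converge to the trivial data in $C^\infty$, and in every Gevrey class of order $s>12$. We determine the time scale of this instability up to logarithms: among data of size $\rho$ in $C^k$, the earliest trapped sphere appears at a time between $c\rho^{-1}$ and $C_k\rho^{-1}|\log\rho|^{10k+23}$. This is the time scale predicted by Bizoń and Rostworowski.

The small scales needed for collapse are created by the evolution. Two shells of matter near conformal infinity, tuned to a resonance with the radial light rays, compress a family of weak beams and amplify their energy at an exponential rate.

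## 1 Introduction

Let the cosmological constant be $\Lambda=-3$. Anti-de Sitter spacetime is $\mathbb R^{3+1}$ with the metric
$$g_{AdS}=-(1+r^2)\,dt^2+(1+r^2)^{-1}dr^2+r^2g_{\mathbb S^2}.$$
Its conformal infinity $\mathcal I$ is timelike, so the evolution of a perturbation depends on a boundary condition. A reflecting condition lets no energy escape. In this setting, Dafermos and Holzegel [7] proposed the following.

**AdS instability conjecture.** *With reflecting boundary conditions on $\mathcal I$, every neighbourhood of the AdS initial data contains data whose evolution forms a black hole.*

The conjecture specifies neither the topology on the data nor the time of collapse. The numerical work of Bizoń and Rostworowski [3] on the Einstein–scalar field system suggests an answer to both questions. The perturbations can be small together with all their derivatives, and the time of collapse is inversely proportional to their energy density. This prediction has been studied through resonant approximations [1, 2, 6] and in position space [8].

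The first proofs of instability are due to Moschidis, for null dust with an inner mirror [13] and then for the Einstein–massless Vlasov system [14]. The data in [14] already contain a hierarchy of very fine scales. They have size $O(\sigma)$ in a scale invariant norm, they are large in $L^\infty$, and they collapse after about $\sigma^{-3/2}$ reflections. Kehle and Moschidis [10, §1.4.1] list as an open problem the construction of weakly turbulent perturbations of AdS which are small in a class of high regularity.

### 1.1 The main result: instability under smooth perturbations

We study the system of [14],
$$Ric_{\mu\nu}-\tfrac12Rg_{\mu\nu}-3g_{\mu\nu}=8\pi T_{\mu\nu}[f],\qquad \mathcal L^{(g)}f=0,\tag{1.1}$$
in spherical symmetry. Here $f\ge0$ is supported on future directed null vectors and $\mathcal L^{(g)}$ is the geodesic spray. The boundary condition is that $f$ is constant along null geodesics reflected off $\mathcal I$.

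**Theorem 1 (rough version).** *There are smooth, spherically symmetric initial data for (1.1), with Vlasov fields supported in a fixed compact set, which converge to the AdS data in $C^\infty$ and in every Gevrey class of order $s>12$, and whose developments contain trapped spheres. In each of the corresponding norms, the shortest time of collapse for data of size $\rho$ is $\rho^{-1+o(1)}$.*

The precise statement is in Section 4.

*Remark.* On these data the norm of [14] is bounded by the $L^\infty$ norm of $f$, so Theorem 1 contains the main result of [14]. The field $f$ scales like the square of a scalar field. The time $\rho^{-1}$ therefore corresponds to the inverse square of the amplitude in [3].

*Remark.* Our upper and lower bounds for the time of collapse differ by a power of $|\log\rho|$, and we have not been able to close this gap. The shape of our data depends on their size; we do not prove collapse for all small multiples of one profile. Analytic data are not covered.

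### 1.2 Sketch of the proof and further discussion

The Vlasov field consists of an *amplifier*, of mass comparable to $\varepsilon$, and of $N+1$ *beams* of far smaller mass.

**The amplifier.** All null geodesics of AdS have the same period. Over times of order $\varepsilon^{-1}$, their parameters evolve by a Hamiltonian system resembling the vorticity equation of a planar fluid. We compute its kernel explicitly. It has a conical singularity on the diagonal, whose shape is the same at every point up to an area preserving linear map. This keeps a concentrated shell together for a time which is a negative power of its thickness.

The amplifier consists of two such shells. We tune their relative motion so that the return map for radial light rays has an attracting fixed point and a parabolic fixed point.

**First stage: compression.** Let $\Gamma$ be the radial ray at the attracting fixed point. Nearly radial matter close to $\Gamma$ contracts towards it and gains energy exponentially. The beams start near the parabolic fixed point, where a displacement $1/k$ causes a delay of order $k$. Beams whose initial sizes are only polynomially different therefore reach $\Gamma$ at very different times, and end up at exponentially separated scales.

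**Second stage: concentration and collapse.** Whenever $\Gamma$ passes the axis, each beam amplifies all the finer ones. We choose the amplitudes so that the accumulated self-interaction of every beam stays small, while the rate of amplification increases geometrically along the chain. In the last passage the finest beam goes from being weak to being strong enough to form a trapped sphere.

**Comparison with earlier work.** The second stage follows the strategy of [13, 14]. The energy exchange between beams, the hierarchy of scales and the collapse of a final beam all come from there. We need a sharper version, with errors that can be summed over more than $\varepsilon^{-1}$ reflections and with only about $|\log\varepsilon|$ beams. The amplifier and the first stage have no counterpart in [14].

Our resonant system is a kinetic analogue of those in [1, 2, 6]. Pairs of thin shells in AdS were studied numerically in [4]. The tuning uses the subharmonic Melnikov method [9]. The confinement estimate is in the spirit of the theory of concentrated vortices [5, 11, 12]. Apart from the reduced equations, the only results we import are the well-posedness statements of [15] collected in Proposition 3.1.

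### 1.3 Outline of the paper

Sections 2 and 3 set up the equations and the initial-boundary value problem. Section 4 states the theorem and proves the lower bound on the time of collapse. Section 5 studies the resonant system, and Section 6 defines the data. The first stage is treated in Section 7 and the second in Sections 8 and 9.

## 2 The Einstein–massless Vlasov system in spherical symmetry

### 2.1 Double null coordinates

Let $g=-\Omega^2du\,dv+r^2g_{\mathbb S^2}$, with axis $\{u=v\}$ and $\mathcal I=\{v=u+\pi\}$. We denote by $m$ the renormalised Hawking mass, and set
$$A\doteq-4\Omega^{-2}\partial_ur\,\partial_vr=1+r^2-\frac{2m}r,\qquad\hat A\doteq\frac A{1+r^2},\qquad\chi\doteq\arctan r .$$
In the developments considered here $\partial_ur<0$, so a sphere is trapped exactly when $A<0$. Where $A>0$, put
$$\kappa\doteq\frac{\partial_vr}A,\qquad\bar\kappa\doteq-\frac{\partial_ur}A,\qquad dV\doteq\kappa\,dv,\qquad dU\doteq\bar\kappa\,du .$$
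The forms $dU,dV$ need not be closed, but they do not depend on the parametrisation of $u,v$. We have $\kappa=\bar\kappa$ on the axis and on $\mathcal I$. On AdS, $\kappa=\bar\kappa=\frac12$ and $\chi=\frac12(v-u)$.

A *particle* is a null geodesic in the support of $f$, continued through its reflections. For a null geodesic with angular momentum $l$, define $E_-\doteq-p^u\partial_ur$, $E_+\doteq p^v\partial_vr$ and the *energy* $E\doteq E_-+E_+$. Then
$$4E_+E_-=Al^2r^{-2}.\tag{2.1}$$
A reflection exchanges $E_-$ and $E_+$. Regarding $f$ as a function on the null cone, put
$$\langle h\rangle\doteq16\pi^2\iint hf\,\frac{dE_-}{E_-}\,l\,dl,\qquad S_\pm\doteq\langle E_\pm^2\rangle,\qquad S_0\doteq\langle E_+E_-\rangle,\qquad\Theta\doteq1-\frac{3m}r+\frac{S_0}A .$$
Thus $2\pi r^2(T_{vv},T_{uu},T_{uv})=(\kappa^2S_-,\bar\kappa^2S_+,\kappa\bar\kappa S_0)$.

In these variables, the field equations of [14, §2] read
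$$dr=A(dV-dU),\qquad dm=(S_-+S_0)\,dV-(S_++S_0)\,dU,\tag{2.2}$$
$$\partial_u\log\kappa=-\frac{2\bar\kappa S_+}{rA},\qquad\partial_v\log\bar\kappa=\frac{2\kappa S_-}{rA}.\tag{2.3}$$
The mass $m$ is constant on $\mathcal I$. Along a null geodesic, $d\log(\Omega^2p^u)=\partial_v\log(\Omega^2/r^2)\,dv$, and similarly for $p^v$. Since $\Omega^2=4\kappa\bar\kappa A$, this gives
$$E_-dV=E_+dU,\qquad d\log E_-=-\frac{2\Theta}rdV+\frac{2S_+}{rA}dU,\qquad d\log E_+=\frac{2\Theta}rdU-\frac{2S_-}{rA}dV,\tag{2.4}$$
$$dE=\frac2{rA}\big(S_+E_-\,dU-S_-E_+\,dV\big).\tag{2.5}$$
In particular $\kappa E$ is constant on ingoing radial rays and $\bar\kappa E$ on outgoing ones. The conservation law for $T_{\mu\nu}$ becomes
$$d(S_+dU-S_0dV)=d(S_-dV-S_0dU)=\frac2r\Big(\frac{S_+S_-}A-\Theta S_0\Big)dU\wedge dV.\tag{2.6}$$

The particle flux $\langle E_-\rangle dV-\langle E_+\rangle dU$ defines a conserved measure $d\mathcal N$ on the set of particles. On a segment of an outgoing or an ingoing ray, respectively,
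$$\int\frac{2S_-}{rA}dV=\int\frac{2E_-}{rA}d\mathcal N,\qquad\int\frac{2S_+}{rA}dU=\int\frac{2E_+}{rA}d\mathcal N,\tag{2.7}$$
where the right hand sides run over the particles crossing the segment. In both cases $|m|$ changes along the segment by $\int E\,d\mathcal N$.

Finally, suppose that $f\le f_0$, and that $E\le E_0$ and $l\le l_0$ on its support over a given point. At that point
$$S_\pm,\ S_0\le Cf_0E_0^2l_0^2.\tag{2.8}$$

### 2.2 Polar coordinates and orbital parameters

Where $A>0$, define $t$ and $\Phi$ by $dt=e^\Phi(dU+dV)$, with $\Phi=0$ on $\mathcal I$ and $t=\pi/2$ at $(u,v)=(0,\pi)$. Then
$$g=-Ae^{-2\Phi}dt^2+A^{-1}dr^2+r^2g_{\mathbb S^2}.$$
Null geodesics follow the Hamiltonian
$$h=e^{-\Phi}E,\qquad E^2=\hat A^2p_\chi^2+\frac{\hat Al^2}{\sin^2\chi},\qquad\hat A=1-2m\frac{\cos^3\chi}{\sin\chi}.\tag{2.9}$$
We account for reflections by extending $\hat A$ and $\Phi$ evenly across $\chi=\pi/2$. On a slice of constant $t$, equations (2.2)–(2.3) give
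$$m=\int_{\chi'<\chi}E'\,d\mathcal N',\qquad\Phi=\int_{\chi'>\chi}\frac{2(E_+'^2+E_-'^2)}{E'r'A'}\,d\mathcal N',\qquad d\mathcal N=8\pi^2f\,d\chi\,dp_\chi\,l\,dl.\tag{2.10}$$

Let $h_0\doteq(p_\chi^2+l^2/\sin^2\chi)^{1/2}$ be the AdS Hamiltonian, and set $b\doteq l/h_0$ and $c\doteq\sqrt{1-b^2}$. The geodesics of AdS are
$$\cos\chi=y\doteq c\sin(t-x),$$
where $x\in\mathbb R/\pi\mathbb Z$ is the time of reflection. In a general spacetime, we assign to $(t,\chi,p_\chi)$ the parameters of the AdS geodesic through that point. They evolve by
$$\dot x=-\partial_{h_0}(h-h_0),\qquad\dot h_0=\partial_x(h-h_0).\tag{2.11}$$
We also write $\beta\doteq1/b$, $z\doteq(x,\beta)$, $\nabla^\perp\doteq(\partial_\beta,-\partial_x)$ and $w\doteq ce^{ix}$. The last is a point of the closed unit disc, defined up to sign. Radial rays have $|w|=1$.

## 3 The characteristic initial-boundary value problem

A function $F(v,p,l)\ge0$ is *admissible* if it is smooth and compactly supported in $(0,\pi)\times(0,\infty)^2$. The following results are Lemmas 3.1 and 3.3, Corollaries 4.2 and 5.1, Proposition 5.1 and Lemma B.1 of [15]. They are restated in [14, §3].

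**Proposition 3.1 (Moschidis).**

1. *An admissible $F$ determines a unique asymptotically AdS data set on $\{u=0\}$ with $f=F(v,p^u\partial_vr,l)$ and $\bar\kappa=\hat A\kappa$. After a smooth reparametrisation of $v$ near $v=\pi$, it has a unique maximal smooth development with reflecting boundary conditions.*
2. *There is $\delta_0>0$ with the following property. If the development contains the strip $\{u<U\}$ and $2m/r\le\delta_0$ there, then it contains $\{u<U'\}$ for some $U'>U$.*
3. *Suppose the development contains a rectangle $[u_1,u_2]\times[v_1,v_2]$ except possibly its future corner. Suppose that $r$, $1/r$ and $m$ are bounded there, and that the momenta are bounded on the two past sides. Then it contains the corner.*
4. *A development containing a trapped sphere has a non-empty black hole region and a future complete conformal infinity.*

We undo the reparametrisation in part 1. Our coordinates are then smooth away from the lines $u,v\in\pi\mathbb Z$ and bi-Lipschitz across them. On the initial cone, $E_-=\hat Ap$. If $F$ is small and supported in a fixed compact subset of $(0,\pi)\times(0,\infty)\times[0,\infty)$, then (2.2)–(2.3) and $\int_0^\pi\bar\kappa\,dv=\pi/2$ give
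$$|\kappa-\tfrac12|+|\bar\kappa-\tfrac12|+|\hat A-1|\le C\|F\|_{L^\infty}\quad\text{on }\{u=0\}.\tag{3.1}$$
The same ordinary differential equations show that the data depend continuously on such $F$.

**Lemma 3.2.** *Consider developments on $\{u\le U\}$ which satisfy $2m/r\le\frac12$ and a common bound on $|\log\kappa|$, $|\log\bar\kappa|$, $f$, and on $E$ and $1/l$ for all particles. Within this class, $(\chi,m,\log\kappa,\log\bar\kappa,f)$ depends continuously, in the supremum norm, on its initial values.*

*Proof.* View $f$ as a function of $(u,v,E_-,l)$. By (2.1), the particles stay in a region $r\ge r_{\min}>0$, and their $E_\pm$ stay in a compact subset of $(0,\infty)$. Also $m=0$ for $r<r_{\min}$. Hence (2.2)–(2.4) form a system of transport equations whose coefficients are Lipschitz functions of the unknowns and of $S_\pm,S_0$, up to $\chi=\pi/2$.

Fix one solution, whose Vlasov field $f$ is Lipschitz, and compare it with a second one. Along the particles of the second, the difference of the Vlasov fields changes at a rate bounded by $C\|f\|_{Lip}$ times the differences of the unknowns. Both solutions obey the same boundary conditions, and all characteristics run forward in $u+v$. Grönwall's inequality in $u+v$ proves the claim. ∎

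## 4 Statement of the main result

Let $u_\dagger(F)\in[0,\infty]$ be the infimum of $u$ over the trapped spheres in the development of $F$. Up to an error of one, $u/\pi$ counts the round trips of a radial light ray.

**Theorem 1 (final version).** *There are a compact set $\mathfrak K\subset(0,\pi)\times(0,\infty)\times[0,\infty)$, a constant $C$, and, for all small $\varepsilon>0$, admissible functions $F_\varepsilon$ supported in $\mathfrak K$, such that the following hold with $L\doteq\log(1/\varepsilon)$.*

1. *For every $k\ge0$ and every multi-index $\alpha$ of length $k$,*
$$|\partial^\alpha F_\varepsilon|\le C^{k+1}(k!)^2\,\varepsilon L^{10k+20}.\tag{4.1}$$
2. *The development of $F_\varepsilon$ contains a trapped sphere, and $u_\dagger(F_\varepsilon)\le\varepsilon^{-1}L^3$. In particular, it has a black hole region and a complete conformal infinity.*

*Conversely:*

3. *For every compact $\mathfrak K$ as above there is $c>0$ such that $u_\dagger(F)\ge c/\rho$ for every admissible $F$ supported in $\mathfrak K$ with $F\le\rho\le c$.*

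For $h>0$, define the Gevrey norm $\|F\|_{s,h}\doteq\sup_\alpha h^{-|\alpha|}(|\alpha|!)^{-s}\|\partial^\alpha F\|_{L^\infty}$.

**Corollary 4.1.** *Let $F$ range over the admissible functions supported in $\mathfrak K$. For every $k$ and all sufficiently small $\rho$,*
$$c\rho^{-1}\le\inf_{\|F\|_{C^k}\le\rho}u_\dagger(F)\le C_k\,\rho^{-1}|\log\rho|^{10k+23}.$$
*For every $s>12$ and $h>0$, we have $\inf_{\|F\|_{s,h}\le\rho}u_\dagger(F)=\rho^{-1+o(1)}$ as $\rho\to0$.*

*Proof.* For the first statement, take $\varepsilon=c_k\rho|\log\rho|^{-10k-20}$. For the second, (4.1) gives
$$\|F_\varepsilon\|_{s,h}\le C\varepsilon L^{20}\exp\big(C_{s,h}L^{10/(s-2)}\big)=\varepsilon^{1-o(1)}.\qquad∎$$

*Proof of part 3 of Theorem 1.* Initially $E\le E_0$, with $E_0$ depending on $\mathfrak K$. Let $U\le c/\rho$, and assume on $\{u\le U\}$ that $E\le2E_0$, $\hat A\ge\frac12$ and $\kappa,\bar\kappa\in[\frac14,1]$.

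By (2.1), $l^2\le r^2E^2/A$. Hence (2.8) gives $S_\pm,S_0\le C\rho r^2/A$, and (2.2) gives $m\le C\rho\min(r^3,1)$. By (2.3), $\log\kappa$ and $\log\bar\kappa$ change along reflected radial rays at a rate $O(\rho)$ with respect to $u+v$. By (2.5), so does $\log E$ along particles. For small $c$, this and (3.1) improve the assumptions. Proposition 3.1(2) completes the argument. ∎

The rest of the paper proves parts 1 and 2.

## 5 Auxiliary results for the resonant system

### 5.1 The interaction kernel

For two AdS geodesics with parameters $w,w'$, define
$$V\doteq\frac{|y|^3}{\sqrt{1-y^2}}\Big(2-\frac{b^2}{1-y^2}\Big),\qquad\mathcal V\doteq V'+(V-V')1_{\{|y|<|y'|\}},\qquad I(w,w')\doteq\int_0^\pi\mathcal V\,dt .\tag{5.1}$$
Expanding (2.9)–(2.10) to first order in the matter gives $h-h_0\approx-h_0\int\mathcal V\,h_0'\,d\mathcal N'$. We therefore set $\mathcal G(z,z')\doteq\beta\beta'I(w,w')$.

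For distinct points $w,w'$ of the open disc, let $2\varrho$ be the length of the chord through them. Let $\zeta>\zeta'$ be their signed distances from its midpoint. Put
$$\mathsf k(w,w')\doteq\int_{\zeta'}^\zeta\Big(\frac{2\varrho}{\varrho^2-s^2}-\varrho-\frac1\varrho\Big)ds,\qquad J(c)\doteq4(\operatorname{artanh}c-c),\qquad Q(c)\doteq\frac{3-c^2}{2c}.$$

**Lemma 5.1.** *We have $I(w,w)=J(c)$ and*
$$I(w,w')=J(c)+J(c')-\mathsf k(w,w')-\mathsf k(w,-w').\tag{5.2}$$

1. *The function $I-J(c')$ is smooth for $|w'|<|w|\le1$. As $c'\to0$,*
$$I=J(c')-Q(c)\,c'^4\sin^4(x-x')+O(c'^6),\tag{5.3}$$
*and this expansion may be differentiated.*

2. *Let $\bar z$ be a point with $0<\bar c<1$. Set $\mathsf s\doteq\bar c/\bar b$ and $\xi\doteq\big(\mathsf s(x-\bar x),(\beta-\bar\beta)/\mathsf s\big)$. Near $(\bar z,\bar z)$, the function $\mathcal G+\mathsf s^2\mathcal K$ is smooth, where*
$$\mathcal K=|\xi-\xi'|\;\Xi\big(\bar\beta,\xi',|\xi-\xi'|,\mathsf n\big),\qquad\mathsf n\doteq\frac{\xi-\xi'}{|\xi-\xi'|}.\tag{5.4}$$
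*Here $\mathcal K$ is symmetric in $\xi,\xi'$, the function $\Xi$ is smooth, and $\Xi(\bar\beta,0,0,\mathsf n)=1+\mathsf n_2^2$ does not depend on $\bar\beta$.*

*Proof.* Along a geodesic, put $\zeta=\dot y$ and $\varrho=\sqrt{1-y^2}=\sqrt{b^2+\zeta^2}$. Since $d\zeta=-y\,dt$,
$$V\,dt=-\operatorname{sgn}(y)\,d\Psi,\qquad\Psi\doteq2\operatorname{artanh}(\zeta/\varrho)-\zeta(\varrho+\varrho^{-1}).$$
At a zero of $y$ we have $|\Psi|=J(c)/2$, which gives $I(w,w)=J(c)$.

The numbers $(\zeta,-y)$ are the coordinates of $w$ in a frame rotating with $t$. Thus $y=\pm y'$ exactly when the first axis is parallel to the chord through $w$ and $\pm w'$. This happens once per period for each sign, and at that moment $\varrho$ and $\zeta$ are the chord quantities above, up to orientation. The two moments cut the period into two arcs. One contains the zero of $y$ and the other the zero of $y'$. Adding the increments of $\Psi$ and $\Psi'$ over them gives (5.2).

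For part 1, use $\operatorname{artanh}(\zeta/\varrho)=\log((\varrho+\zeta)/b)$. The terms $\log b$ cancel in (5.2), so $I-J(c')$ is smooth up to $|w|=1$. It is even in $w'$, and equals $\int_{|y|<|y'|}(V-V')\,dt$. To leading order in $c'$, the domain of integration is $c|t-x|<c'|\sin(x-x')|$. On it, $V\approx(1+c^2)|y|^3$ and $V'\approx|y'|^3$. Integrating gives (5.3).

For part 2, choose the signs of $w,w'$ so that they are close. The only singular term in $\mathcal G$ is then $\mathsf s^2\mathcal K\doteq\beta\beta'\mathsf k(w,w')$, which has the form (5.4) by the definition of $\mathsf k$. For an infinitesimal displacement $dw$, corresponding to $d\xi$,
$$\mathsf k=|dw|\Big(\frac{2\varrho}{b^2}-\varrho-\frac1\varrho\Big),\qquad\varrho\,|dw|=b^2|d\xi|,\qquad|dw|^2=b^2d\xi_1^2+b^4d\xi_2^2 .$$
Hence $\mathsf k=c^2(d\xi_1^2+2\,d\xi_2^2)/|d\xi|$, as claimed. ∎

### 5.2 A resonant pair of shells

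In the rest of this section a dot is the derivative in a slow time $\tau$. Two point shells with weights $\alpha_1,\alpha_2>0$ obey
$$\alpha_j\dot z_j=\nabla^\perp_{z_j}H,\qquad H\doteq\tfrac12\sum_j\alpha_j^2\beta_j^2J(c_j)+\alpha_1\alpha_2\,\mathcal G(z_1,z_2).\tag{5.5}$$
This system conserves $H$ and $\alpha_1\beta_1+\alpha_2\beta_2$. A radial ray in the field of the shells obeys
$$\dot x=\mathsf u(x)\doteq\sum_j\alpha_j\beta_jI(e^{ix},w_j).\tag{5.6}$$
Set $\Delta\doteq x_1-x_2$ and $\psi\doteq x_1-x$.

**Proposition 5.2.** *There are weights $\alpha_1,\alpha_2$ and a solution of (5.5) with the following properties.*

1. *We have $0<c_2<c_1<\frac1{20}$, $\Delta(0)=0$ and $\dot\Delta>0$. The triple $(\Delta\bmod\pi,\beta_1,\beta_2)$ is periodic, with a period $T_1$ in which $\Delta$ increases by $\pi$.*
2. *The return map $\mathcal P:\psi(0)\mapsto\psi(T_1)-\pi$ has fixed points $\psi_-<\psi_+$, with $\mathcal P(\psi)<\psi$ between them, and*
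$$\varkappa\doteq\mathcal P'(\psi_-)\in(0,1),\qquad\mathcal P'(\psi_+)=1,\qquad\mathcal P''(\psi_+)<0 .$$

*Proof. Step 1: the unperturbed problem.* Take $\alpha_1=1$, and fix a small initial value $c$ of $c_1$, with corresponding $\beta$. On its own, the first shell moves with speed $\omega_1\doteq\frac12\partial_\beta(\beta^2J)=\beta(J+2c)$. By (5.3), a ray then obeys $\dot\psi=W$, where
$$W(\psi,\beta)\doteq\omega_1-\beta I(e^{i\psi},c)=2\beta c+\beta c^4\sin^4\psi+O(c^6)>0 .\tag{5.7}$$
Define $\omega_0$ by $\pi/\omega_0=\int_0^\pi d\psi/W$. Since $I>0$, we have $\omega_0<\omega_1$.

*Step 2: the perturbation.* Take $c_2(0)=\gamma$ and $\alpha_2=\omega_2/(2\gamma)$, where $\gamma\to0$ and $\omega_2=\omega_1-\omega_0+O(\gamma)$. Put $\mu\doteq\alpha_2\gamma^4$, which is comparable to $\gamma^3$. On bounded time intervals, (5.3), (5.5) and the conservation of $\beta_1+\alpha_2\beta_2$ give
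$$\dot\beta_1=\mu\beta Q\,\partial_\Delta\sin^4\Delta+o(\mu),\qquad c_2=\gamma(1+O(\gamma^2)),\qquad\dot\Delta=\omega_1-\omega_2+O(\gamma).$$
Since $\dot\Delta\ne0$, the two conservation laws determine $\beta_1,\beta_2$ as periodic functions of $\Delta$. This proves part 1. The period $T_1=\pi/(\omega_1-\omega_2)+O(\gamma)$ is continuous in $\omega_2$.

The term $\alpha_2\beta_2J(c_2)$ occurs in both $\dot x_1$ and $\dot x$, and cancels in $\dot\psi$. Hence $\dot\psi=W+\mu\mathcal F+o(\mu)$, together with all derivatives in $\psi$, where
$$\mathcal F=\sin^4(\Delta-\psi)+\Big[\frac{\beta Q}{\omega_0}\partial_\beta W-\partial_\beta(\beta Q)\Big]\sin^4\Delta .$$
In the angle variable $\phi\doteq\omega_0\int_0^\psi d\psi/W$, the return map is
$$\phi\mapsto\phi+(\omega_0T_1-\pi)+\mu\mathcal M(\phi)+o(\mu),\qquad\mathcal M(\phi)\doteq\int_0^\pi\frac{\mathcal F}W\big(\psi(\phi+\Delta),\Delta\big)\,d\Delta .\tag{5.8}$$

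*Step 3: the function $\mathcal M$ for small $c$.* Using $\partial_\beta=b^3c^{-1}\partial_c$, we find
$$\frac{\beta Q}{\omega_0}=\frac{3+O(c^2)}{4c^2},\qquad\partial_\beta W=\frac2c+4c^2\sin^4\psi+O(c^4),\qquad\partial_\beta(\beta Q)=-\frac{3+O(c^2)}{2c^3}.$$
The bracket in $\mathcal F$ is therefore $C_c+3\sin^4\psi+O(c^2)$, where $C_c=3c^{-3}(1+O(c^2))$ does not depend on $\psi$. By (5.7), $2\beta c/W=1-\frac12c^3\sin^4\psi+O(c^5)$. It follows that
$$2\beta c\,\frac{\mathcal F}W=C_c\sin^4\Delta+\sin^4(\Delta-\psi)+\tfrac32\sin^4\Delta\,\sin^4\psi+O(c^2).$$
The first term contributes a constant to $\mathcal M$. Integrating the others, we obtain, as $c\to0$ and with all derivatives,
$$\frac{2c}\pi\big(\mathcal M(\phi)-\mathcal M(0)\big)\to\tfrac5{16}(1-\cos2\phi)-\tfrac{35}{256}(1-\cos4\phi)=\tfrac5{32}\sin^2\phi\,(4-7\cos^2\phi).$$
The limit has a non-degenerate local maximum, with value $0$, at $\phi=0$. It has a zero with negative slope at $\phi=-\arccos\sqrt{4/7}$, and it is negative between these two points.

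Fix $c$ small and then $\gamma$ small. As $\omega_2$ varies by $O(\gamma)$, the number $\omega_0T_1-\pi$ covers $[-\gamma,\gamma]$. By the intermediate value theorem, we can choose $\omega_2$ so that the local maximum near $\phi=0$ of the displacement in (5.8) equals zero. This proves part 2. ∎

We fix this solution once and for all. All later constants may depend on it.

### 5.3 Confinement of thin shells

**Lemma 5.3.** *Let $\theta\to0$ and $T\ge1$, with $\theta T^4\to0$. For $j=1,2$, let $\pi_j$ be a probability measure on Lipschitz paths $z(\tau)$, $0\le\tau\le T'\le3T$, which start within $O(\theta)$ of $z_j(0)$. Suppose that*
$$\dot z=\sum_j\alpha_j\int\nabla_z^\perp\mathcal G(z,z')\,d\pi_j'+O(\theta^2)\tag{5.9}$$
*for as long as the configuration stays near the periodic orbit. Here $\nabla\mathcal K$ is set to zero on the diagonal. Then:*

1. *All paths of $\pi_j$ stay within $\theta^{1/3}$ of their centre $\bar z_j\doteq\int z\,d\pi_j$, and $\int|z-\bar z_j|\,d\pi_j=O(\theta)$.*
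2. *The centres solve (5.5) up to $O(\theta)$, and $(\bar x_1-\bar x_2,\bar\beta_1,\bar\beta_2)$ stays within $O(\theta T)$ of the periodic orbit.*

*Proof.* Let $D$ be the larger of the two mean distances to the centres, and $Z$ the largest distance of a path from its centre. We argue by continuity, assuming that $Z\le\theta^{1/3}$ and that the centres are near the orbit.

Fix $j$, and use the coordinates $\xi$ of Lemma 5.1 centred at $\bar z_j(\tau)$. By (5.4), $\mathcal K$ is comparable to $|\xi-\xi'|$ and has bounded gradient. Moreover,
$$|(\nabla_\xi+\nabla_{\xi'})\mathcal K|\le C|\xi-\xi'|,\qquad|\partial_{\bar\beta}\mathcal K|\le CZ|\xi-\xi'|,\qquad|\nabla_\xi\mathcal K(\xi,\xi')-\nabla_\xi\mathcal K(\xi,0)|\le C\frac{|\xi'|}{|\xi|}.\tag{5.10}$$
The factor $Z$ in the second bound is there because the leading part of $\Xi$ does not depend on $\bar\beta$. By symmetry and the first bound, the centres solve (5.5) up to $O(D+\theta^2)$.

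Expand the smooth parts of (5.9) about the centres. Terms linear in $z'-\bar z_1$ or $z'-\bar z_2$ integrate to zero. Since $z\mapsto\xi$ preserves area, we obtain
$$\dot\xi=-\alpha_j\mathsf s^2\,\nabla^\perp e(\xi)+\mathsf v+O(Z|\xi|+ZD+\theta^2),\qquad e(\xi)\doteq\int\mathcal K(\xi,\xi')\,d\pi_j'+\mathsf Q(\xi).\tag{5.11}$$
The vector $\mathsf v=O(D+\theta^2)$ is the same for all paths. The quadratic form $\mathsf Q$ collects the linearised smooth field and the stretching of the frame. In the latter we replace $\dot{\mathsf s}$ by its value according to (5.5), which changes only the error term. The coefficients of $\mathsf Q$ are then smooth functions of the two centres.

The quantity
$$\mathcal D_j\doteq\tfrac12\iint\mathcal K\,d\pi_j\,d\pi_j'+\int\mathsf Q\,d\pi_j$$
is comparable to $\int|\xi|\,d\pi_j$. Its derivative is $\int\nabla e\cdot\dot\xi\,d\pi_j$ plus its explicit dependence on $\tau$, which is $O(ZD)$ by (5.10). The first term of (5.11) contributes nothing, and $\int\nabla e\,d\pi_j=O(D)$ by symmetry. Therefore
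$$|\dot{\mathcal D}_j|\le C(ZD+\theta^2).$$
Since $ZT\to0$, we get $D\le C\theta$.

For a single path, $e_0\doteq\mathcal K(\xi,0)+\mathsf Q(\xi)$ is comparable to $|\xi|$. By (5.10), $|\nabla e-\nabla e_0|\le CD/|\xi|$. Hence
$$\Big|\frac d{d\tau}e_0^2\Big|\le C(D+Z^3+\theta^2)\le C\theta .$$
Thus $Z\le C(\theta T)^{1/2}=o(\theta^{1/3})$.

Finally, the two conserved quantities of (5.5), evaluated at the centres, change by $O(\theta T)$. The orbit is a regular component of their level set, because $\dot\Delta\ne0$. This proves part 2 and closes the argument. ∎

## 6 Construction of the initial data and notation

### 6.1 The hierarchy of parameters

With $L=\log(1/\varepsilon)$, set
$$T\doteq L^{9/4},\qquad\theta\doteq L^{-10},\qquad N\doteq\lceil L\log L\rceil,\qquad M\doteq\lceil N\log N\rceil,\qquad a_0\doteq\exp(-L^{17/8}),$$
$$P\doteq e^N,\qquad q\doteq\varkappa^M,\qquad R\doteq q^{-1/2},\qquad\eta\doteq R^{-1/2},\qquad n_*\doteq\lfloor T/\varepsilon\rfloor .$$
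For every fixed $C$, as $\varepsilon\to0$,
$$\varepsilon^{-C}\le P,\qquad P^C\eta\to0,\qquad NM=o(T),\qquad a_0\le q^{CN},\qquad\theta T^4\to0 .\tag{6.1}$$

We will choose constants $c_*$, $K$, $\delta$, $\sigma$, $B$ in this order, and then take $\varepsilon$ small. The notation $O^*(\cdot)$ allows a factor $L^C$, and $\lesssim$ allows a factor $P^C$. The notation $\asymp$ means comparable up to constants independent of $\varepsilon$, $\delta$, $\sigma$ and $B$.

### 6.2 The initial data family

Fix a non-zero function $0\le\varphi\le1$ of Gevrey class $2$, supported in $[1,2]$. Translate the solution of Proposition 5.2 in $x$ so that, with $x_0\doteq x_1(0)=x_2(0)$, none of $x_0$, $x_0-\psi_-$, $x_0-\psi_+$ equals $\pi/2$ modulo $\pi$. The corresponding AdS geodesics then cross $\{u=0\}$ in its interior.

*The amplifier.* Let $(x,\beta)(v,p,l)$ be the parameters of the AdS geodesic through $(0,v)$ with $E_-=p$ and angular momentum $l$. Define
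$$F^{A}\doteq C_\varphi\,\varepsilon\theta^{-2}\sum_{j=1,2}\alpha_j\,\varphi\Big(\frac{x-x_0}\theta\Big)\varphi\Big(\frac{\beta-\beta_j(0)}\theta\Big)\varphi(l).$$
The constant $C_\varphi$ is chosen so that, on AdS, the $j$-th summand has $\int l\,d\mathcal N=\varepsilon\alpha_j$.

*The beams.* Let $(\psi_k)_{k\in\mathbb Z}$ be an orbit of $\mathcal P$ in $(\psi_-,\psi_+)$, and put $d_k\doteq\psi_k-\psi_{k+1}>0$. By Proposition 5.2,
$$\sum_kd_k<\infty,\qquad d_k\asymp k^{-2}\quad\text{as }k\to-\infty.$$
Let $v(\psi)\in(0,\pi)$ be congruent to $x_0-\psi+\pi/2$ modulo $\pi$. We denote by $\Gamma$ the reflected radial ray which starts ingoing at $(0,v(\psi_-))$.

For $1\le i\le N+1$, put $k_i\doteq(N+2-i)M$ and $b_i\doteq c_*d_{-k_i}$, and define
$$F^i\doteq a_i\,q^{2i}b_i^{-4}\;\varphi\Big(\frac{v-v(\psi_{-k_i})}{b_i}\Big)\varphi(p)\,\varphi\Big(\frac l{b_i}\Big).$$
The amplitudes depend on one parameter $a\in[0,a_0]$:
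$$a_i\doteq a(1-\sigma)^{i-1}\quad(i\le N),\qquad a_{N+1}\doteq Ba_N .$$

We take $F=F^A+\sum_iF^i$. The function $F_\varepsilon$ of Theorem 1 corresponds to the value of $a$ selected in Lemma 9.1.

For every $a$, the function $F$ is admissible and supported in a fixed compact set $\mathfrak K$. The map $(v,p,l)\mapsto(x,\beta)$ is analytic near the support of $F^A$, and $b_i\ge T^{-3}\ge\theta$. The Gevrey bounds for $\varphi$ therefore give (4.1).

## 7 The first stage of the instability: compression of the beams

### 7.1 Averaging for the amplifier

In this subsection we assume that the development contains $\{u\le U\}$, with $U\le2\pi T/\varepsilon$, and that $2m/r\le\frac12$ there. We also assume that the particles of the beams satisfy
$$l\le\frac E{10}\ \text{ wherever }r\ge1,\qquad\int\sup E\,d\mathcal N\le q^{1/2},\qquad\int\sup\frac Er\,d\mathcal N\le N .\tag{H}$$
The suprema are taken along each particle.

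By (2.10), the beams then contribute $O(q^{1/4})$ to $\hat A$ and $\Phi$ in $\{r\ge q^{1/4}\}$, and at most $CN$ to $\Phi$ everywhere. They therefore delay a radial ray by at most $P^Cq^{1/4}\le\varepsilon^3$ per round trip.

Put $\tau\doteq\varepsilon(t-4\pi)/\pi$. Fix a smooth function $\phi$ supported in $[-2\pi,0]$ with $\sum_{k\in\mathbb Z}\phi(s+k\pi)=1/\pi$. For an amplifier particle, set $\tilde z(t)\doteq\int\phi(s)z(t+s)\,ds$.

**Lemma 7.1.** *Under these assumptions, the amplifier stays in $\{r\ge10\}$, and its particles have energies $\asymp1$. The paths $\tilde z$ satisfy $|\tilde z-z|=O^*(\varepsilon)$. With $\pi_j$ the normalised measure $l\,d\mathcal N$ of the $j$-th shell, they satisfy the hypotheses and conclusions of Lemma 5.3.*

*Proof.* Up to $t=4\pi$, the estimates in Section 4 apply with $\rho=O^*(\varepsilon)$. Hence at that time the parameters $(x,\log b)$ of all particles, and the parameter $x$ of $\Gamma$, are within $O^*(\varepsilon)$ of their AdS values. The $j$-th shell has $\int l\,d\mathcal N=\varepsilon\alpha_j(1+O^*(\varepsilon))$.

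*A first bound.* Assume, by continuity, that each amplifier particle has $\beta$ close to the range of the corresponding $\beta_j$. It then has $r\ge10$ and $|\dot\chi|\le\frac1{10}$. Since $f\le C\varepsilon\theta^{-2}$, the amplifier contributes $O^*(\varepsilon)$ to $\partial_\chi m$ and $\partial_\chi\Phi$.

By (H), a beam particle crosses an amplifier particle with relative speed at least $\frac12$, and a bounded number of times in unit time. The contribution of the beams to $\partial_\chi m$ and $\partial_\chi\Phi$, integrated along an amplifier particle over unit time, is thus $O(q^{1/2})$. By (2.11),
$$z\text{ has total variation }O^*(\varepsilon)\text{ in unit time.}\tag{7.1}$$

A radial ray takes time $\pi+O(\varepsilon)$ for a round trip, so $\tau\le3T$. The slices which are cut off by $\{u=U\}$ fill a layer of bounded duration. There we use only (7.1), whose proof involves local densities, the bound $m\le m|_{\mathcal I}$, and the part of the slice outside the particle.

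*The averaged equation.* Expanding (2.9)–(2.11) gives
$$\frac{dz}{dt}=\int\nabla_z^\perp(\beta\beta'\mathcal V)\,l'd\mathcal N'+\text{error}.$$
The integral runs over the amplifier, and the error has integral $O^*(\varepsilon^2)$ over unit time. The integrand is the sum of a bounded function, Lipschitz apart from a jump at $|y|=|y'|$, and of Dirac masses at $y=\pm y'$ with smooth coefficients.

Integrate against $\phi$. We compare the result with the same expression for parameters frozen at $\tilde z,\tilde z'$, which is $\pi^{-1}\int\nabla^\perp\mathcal G(\tilde z,\tilde z')\,l'd\mathcal N'$. Let $\varsigma\doteq\varepsilon^{1/3}$.

- Suppose $|\tilde z-\tilde z'|\ge\varsigma$. The frozen functions $y\mp y'$ are sinusoids of amplitude at least $\varsigma/C$. The true functions differ from them by $O^*(\varepsilon)$ in $C^1$, because the velocity $\partial h/\partial p_\chi$ contains no derivative of the metric. The zeros therefore move by $O^*(\varepsilon/\varsigma)$, and the weights $|\dot y\mp\dot y'|^{-1}$ at the zeros change by $O^*(\varepsilon/\varsigma^2)$. These particles give a total error $O^*(\varepsilon^2/\varsigma^2)$.
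- The remaining particles stay in a disc of radius $2\varsigma$. At each time, $l\,d\mathcal N$ has density $O^*(\varepsilon)$ with respect to $dz$, and the curves $\{y'=\pm y\}$ meet the disc in length $O(\varsigma)$. These particles contribute $O^*(\varepsilon\varsigma)$ to either expression.

Hence $\tilde z$ solves (5.9) in the time $\tau$, with error $O^*(\varepsilon^{1/3})\le\theta^2$. Lemma 5.3 and (7.1) now improve the assumption on $\beta$. ∎

From now on, $\mathsf u$ and $\psi$ are formed with the centres $\bar z_j(\tau)$. Let $\tau_k$ be the slow time at which $\bar x_1-\bar x_2$ has increased by $k\pi$. Then $\tau_k=kT_1+O(\theta T^2)$.

Let $h^A$ be the Hamiltonian (2.9) with only the amplifier retained in (2.10), and write
$$h^A-h_0=-h_0\,\mathcal W(t,x,b^2).$$
At points with $r\le10$, the function $\mathcal W$ depends only on $t$. Apart from the contribution of the beams, (2.11) reads
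$$\frac{dx}{dt}=\mathcal W-2b^2\partial_{b^2}\mathcal W,\qquad\frac d{dt}\log h_0=-\partial_x\mathcal W .\tag{7.2}$$

**Lemma 7.2.** *Let $(x,b^2)(t)$ be a curve with $0\le b\le\frac1{10}$, which varies by $O^*(\varepsilon)$ in unit time and has derivative $O^*(\varepsilon)$ whenever the corresponding point has $r\ge2$. Over a bounded interval of slow time,*
$$\int|\nabla_{x,b^2}\mathcal W|\,dt\le C,\qquad\int\partial_x^j\mathcal W\,dt=\int\partial_x^j\mathsf u(x)\,d\tau+O(\theta+\sup b^2),\quad j=0,1.\tag{7.3}$$
*Moreover, the ray $\Gamma$ satisfies*
$$\psi_\Gamma(\tau_k)=\psi_-+O(\theta T)\pmod\pi,\qquad\int_{\tau_k}^{\tau_{k+1}}\partial_x\mathsf u(x_\Gamma)\,d\tau=\log\varkappa+O(\theta T).\tag{7.4}$$

*Proof.* Up to an error $O^*(\varepsilon^2)$ in $C^1$, we have $\mathcal W=\int\mathcal V\,h_0'\,d\mathcal N'$, integrated over the amplifier. The curve crosses every amplifier particle with relative speed at least $\frac12$. This gives the first bound. It also lets us freeze the parameters as in the previous proof, now with relative error $O^*(\varepsilon)$.

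The time average of $\mathcal W$ is thus $\frac\varepsilon\pi\sum_j\alpha_j\int\beta'I(w,w')\,d\pi_j'$, and likewise after one derivative in $x$. By Lemmas 5.1(1) and 5.3, replacing $w'$ by the centres and $b$ by $0$ costs a relative error $O(\theta+b^2)$. This proves (7.3).

Along $\Gamma$ we have $dx/dt=1-\hat Ae^{-\Phi}$. By the remark after (H), this equals $\mathcal W(t,x,0)$ up to an error with integral at most $\varepsilon^3$ per round trip. By (7.3) and Lemma 5.3(2),
$$\psi_\Gamma(\tau_{k+1})=\mathcal P(\psi_\Gamma(\tau_k))+O(\theta T)\pmod\pi .$$
Since $\psi_-$ is attracting, the first part of (7.4) follows. The second follows from the variational equation of (5.6). ∎

### 7.2 Formation of the hierarchy of scales

Put $k_*\doteq(N+2)M$. Let $\{u=u_0\}$ be the cone which meets the $\lfloor k_*T_1/\varepsilon\rfloor$-th ingoing leg of $\Gamma$ at $r=\frac12$.

For an ingoing particle near an ingoing leg of $\Gamma$, define its *lead* by $X\doteq2\int dV$. The integral is taken along the outgoing cone from the particle to $\Gamma$. Near an outgoing leg, the lead is $2\int dU$ along the ingoing cone. Set $\mathcal E_i\doteq b_iq^{-i}$.

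**Proposition 7.3.** *For small $c_*$ there is a constant $K$ with the following property. For every $a\in[0,a_0]$, the development contains $\{u\le u_0\}$, where $2m/r=O(\varepsilon)$ and (H) holds. The particles of beam $i$ cross $\{u=u_0\}$ ingoing, with*
$$X/q^i,\ \ E/\mathcal E_i\in[2/K,K/2].\tag{7.5}$$

*Proof.* Assume by continuity that $q^{N+2}\le b\le\frac1{20}$ for all beam particles. Their energies and inverse radii are then at most $Cq^{-N-2}$. By (2.8) and (6.1), the beams contribute at most $a_0q^{-CN}\le q^{4N}$ to $m/r$, to $\Phi$ and to the equations for $(x,\log b)$. Hence (H) holds, Lemmas 7.1 and 7.2 apply, and the solution continues by Proposition 3.1(2).

Follow a particle of beam $i$. Label by $k$ its state at slow time $\tau_{k+k_i}$, so that it starts at $k=-k_i$. Let $k_0$ be a large constant.

*Leaving the parabolic point: $k\le k_0$.* By (7.2)–(7.3), one step maps
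$$\psi\mapsto\mathcal P(\psi)+O(b^2+\theta T),\qquad\log b\mapsto\log b+\log\mathcal P'(\psi)+O(b^2+\theta T).$$
Within distance $d_k$ of $\psi_k$, we have $\mathcal P'=(d_{k+1}/d_k)(1+O(d_k))$. Put $e_k\doteq|\psi-\psi_k|/d_k$ and $\hat b_k\doteq b/d_k$. While both are at most $1$,
$$e_{k+1}\le(1+Cd_k)e_k+C\hat b_k^2d_k+\frac{C\theta T}{d_k},\qquad\Big|\log\frac{\hat b_{k+1}}{\hat b_k}\Big|\le C(d_k+\theta T).$$
Initially $e_k\le Cc_*$ and $\hat b_k\in[c_*/4,4c_*]$. We have $\sum d_k<\infty$ and $\sum\theta T/d_k=O(\theta T^4)\to0$. Hence, up to $k=k_0$,
$$e_k\le Cc_*,\qquad c_*/C\le\hat b_k\le Cc_* .$$
For small $c_*$ this gives $b\le\frac1{40}$. At $k=k_0$, the difference $\tilde X\doteq x_\Gamma-x=\psi-\psi_\Gamma$ is within a factor $2$ of $\psi_{k_0}-\psi_->0$, and $b\le\tilde X$.

*Approaching $\Gamma$: $k\ge k_0$.* Here we need errors proportional to $\tilde X$. Let $\gamma_s(t)$, $0\le s\le1$, interpolate linearly between $(x,b^2)$ and $(x_\Gamma,0)$. By (7.2),
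$$\frac{d\tilde X}{dt}=\tilde X\int_0^1\partial_x\mathcal W(\gamma_s)\,ds-b^2\int_0^1\partial_{b^2}\mathcal W(\gamma_s)\,ds+2b^2\partial_{b^2}\mathcal W(\gamma_0)+O(q^{4N}).$$
Divide by $\tilde X$, and apply Lemma 7.2 to each $\gamma_s$. If $b\le2\tilde X$ and $\tilde X\ge q^{N+2}$ at the start of a step, then over that step both $\log\tilde X$ and $\log b$ change by
$$\log\varkappa+O(\tilde X+\theta T).$$
For large $k_0$, the quantity $\tilde X$ therefore decays geometrically, and the errors have a small sum. Hence $\tilde X\asymp b\asymp\varkappa^k$.

The cone $\{u=u_0\}$ meets $\Gamma$ at slow time $\tau_{k_*}+o(1)$. Since $k_*-k_i=iM$, at that time $\tilde X\asymp b\asymp q^i$. This closes the continuity argument, and gives $E\asymp l/b\asymp\mathcal E_i$.

In $\{r\le1\}$, the metric agrees with $g_{AdS}$ up to $O(q^{4N})$, after a change of $t$ with derivative $1+O(\varepsilon)$. Thus $X=(1+o(1))\tilde X+O(b^2)$, and (7.5) follows. ∎

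## 8 Beam interactions and energy concentration

### 8.1 The strength of the beams

Number the passages of $\Gamma$ through the axis after $u_0$ by $n=0,1,\dots,n_*$. Let $E_\Gamma$ be the energy of $\Gamma$. Starting from $\lambda_i(-1)\doteq1$, we make the following definitions.

- For $1\le i\le N+2$, $u_i(n)$ is the value of $u$ at which $\Gamma$, ingoing in passage $n$, reaches $r=Rq^i/\lambda_1(n-1)$.
- $G_i(n)\ge0$ is the increase of $\log E_\Gamma$ between $u_i(n)$ and $u_{i+1}(n)$.
- $\lambda_1(n)$ is the factor by which $E_\Gamma$ changes between $u_0$ and $u_1(n)$, omitting the intervals $[u_1(n'),u_{N+2}(n')]$ for $n'<n$.

Finally, set
$$\lambda_{i+1}(n)\doteq\lambda_i(n)\exp\sum_{n'\le n}G_i(n'),\qquad\nu_i(n)\doteq a_i\lambda_i(n)^2,\qquad s_i(n)\doteq\sum_{n'\le n}\nu_i(n').\tag{8.1}$$
We will see that $\lambda_i$ is the factor by which beam $i$ has been compressed and amplified, and that $\nu_i$ is comparable to its mass divided by its width. The sum $s_i$ measures its accumulated self-interaction. Note that $s_i(n)$ is determined by the solution in $\{u\le u_i(n)\}$.

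**Proposition 8.1.** *There are constants $0<c_0<1<C_0$ such that the following holds for small $\delta$. Suppose the development contains $\{u<U\}$, where $U$ is not later than $u_{N+1}(n_*)$. Suppose that $s_i(n)\le2\delta$ whenever $u_i(n)<U$. Then $2m/r\le C_0\delta$, the development extends beyond $u=U$, and the following hold up to time $U$.*

1. *The particles of beam $i$ cross $\{u=u_i(n)\}$ ingoing, with*
$$\lambda_i(n)X/q^i,\ \ E/(\lambda_i(n)\mathcal E_i)\in[1/K,K].\tag{8.2}$$
*By that time, the beams $j<i$ have already passed the axis and been reflected off $\mathcal I$.*

2. *We have*
$$c_0\nu_i(n)\le G_i(n)\le C_0(\nu_i(n)+\eta).\tag{8.3}$$

3. *For $-1\le n'\le n$,*
$$\lambda_1(n)\ge c_0\,e^{c_0\varepsilon(n-n')}\lambda_1(n').\tag{8.4}$$

### 8.2 Proof of Proposition 8.1

We argue by continuity in $u$, one passage at a time, so that (8.3)–(8.4) are available for the earlier passages. The bootstrap assumptions, in $\{u\ge u_0\}$, are that the amplifier stays in $\{r\ge2\}$ and that
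$$\frac{2m}r\le\frac12,\qquad S_\pm,S_0\le P^4,\qquad\int\frac{2S_+}{rA}dU\le N,\qquad\int\frac{2S_-}{rA}dV\le N.\tag{B}$$
The integrals are taken over arbitrary ingoing and outgoing rays, respectively. Thus $\kappa$, $\bar\kappa$ and $E_\Gamma$ change by a factor at most $P$ along each leg of a radial ray.

**Step 1: propagation away from the axis.** We follow beam $i$ between its passages $n-1$ and $n$, starting from $\{u=u_0\}$ if $n=0$. Put $\ell\doteq q^i/\lambda_1(n-1)\le Cq$. By (B) and (8.3), both $q^i/\lambda_i(n-1)$ and $q^i/\lambda_i(n)$ equal $\ell$ up to powers of $P$.

Consider a strip between two ingoing rays, of width $\int dV\lesssim\ell$, restricted to $r\gtrsim R\ell$. By (B), it does not matter on which cone the width is measured. Define
$$\varpi\doteq\frac2{rA}(S_+dU-S_0dV).$$
This form vanishes on $\mathcal I$. By (2.2), (2.6) and (B), $|d\varpi|\lesssim r^{-2}\,dU\,dV$. On ingoing rays $dU=-dr/A$, so the integral of $|d\varpi|$ over the strip is $\lesssim1/R$. By Stokes' theorem, the integrals of $\varpi$ along two causal curves which traverse the strip between the same cones, or from $\mathcal I$ to the same cone, differ by $O(\eta)$.

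On an ingoing ray, $\varpi=-d\log\kappa$. Hence $\kappa$ changes by the same factor, up to $1+O(\eta)$, along all rays of the strip.

Now take an ingoing particle of beam $i$. While $E_-$ stays within a factor $4P$ of its starting value, (2.1) and (2.4) give
$$\frac{E_+}{E_-}\lesssim\ell^2(1+r^{-2}),\qquad dV\lesssim\frac{\ell^2}{r^2}\,|dr|.\tag{8.5}$$
So the particle stays ingoing, and its total drift is $\int dV\lesssim\ell/R$. By (2.4), $d\log E_-=\varpi+O(P^C/r)\,dV$ along it. Its energy therefore changes by the same factor, up to $1+O(\eta)$, as that of the radial ray through its starting point. This improves the assumption on $E_-$.

The same argument applies to outgoing strips, using the second form in (2.6). On $\mathcal I$, an outgoing strip continues as an ingoing one, with $\kappa=\bar\kappa$. Applying this to the strips between a particle and $\Gamma$, we find that
$$E/E_\Gamma\ \text{ and }\ XE_\Gamma\ \text{ are preserved up to a factor }1+O(\eta)\tag{8.6}$$
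on the whole journey from $r\approx R\ell$ to $\mathcal I$ and back to $\{u=u_i(n)\}$.

**Step 2: the passage near the axis.** Fix $n$ and $i$, and assume (8.2). Measure lengths in units of $\ell_i\doteq q^i/\lambda_i(n)$ and energies in units of $\lambda_i(n)\mathcal E_i$. Rescale $f$ so that $S_\pm,S_0$ are unchanged. The equations of Section 2.1 keep their form, with $A=1+\ell_i^2r^2-2m/r$. Writing $\nu\doteq\nu_i(n)$, beam $i$ now satisfies
$$l\in[1,2],\qquad f\le\nu,\qquad\int d\mathcal N\asymp\nu .\tag{8.7}$$

Reparametrise $v$ so that $\kappa=\frac12$ on $\{u=u_i\}$ and $v=0$ on the ingoing leg of $\Gamma$. Reparametrise $u$ so that the axis is again $\{u=v\}$. Then $|u_i|$ equals $R$ up to powers of $P$. We work in the region
$$\mathcal B\doteq\{u_i\le u\le u_{i+1},\ v\le|u_i|\},$$
where $\ell_i^2r^2\le\eta$. Only the beams $j\ge i$ meet $\mathcal B$.

For a particle of beam $i$, define
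$$Y\doteq uE_++vE_- .$$
In Minkowski space, $Y$ is conserved because of the dilation symmetry. On $\{u=u_i\}$ we have $Y/E=-X+O(\eta)$. Put $\nu'\doteq\nu+\eta$. We claim that, in $\mathcal B$,
$$\kappa,\bar\kappa=\tfrac12+O(\nu'),\qquad E\text{ and }Y\text{ change by }O(\nu')\text{ along beam }i.\tag{8.8}$$

Assume by continuity that $\kappa,\bar\kappa\in[\frac14,1]$, and that $E$ and $-Y/E$ lie in $[\frac1{2K},2K]$. Then $r\asymp v-u$. On beam $i$, (2.1) gives $r\ge1/C$ and $\min(E_+,E_-)\le Cr^{-2}$. Also
$$\frac YE=u+(v-u)\frac{E_-}E=v-(v-u)\frac{E_+}E .$$
It follows that $u\le-\frac1{2K}$ and $r\asymp1+|u|+|v|$ on beam $i$. Moreover $|v|\le C$ where $E_+\le E_-$, and $|u|\le C$ where $E_-\le E_+$. For fixed $r$ and $l$, the possible values of $E_-$ have bounded logarithmic measure. The contribution of beam $i$ therefore satisfies
$$S_+\le C\nu\,(1_{\{|u|\le C\}}+r^{-4}),\qquad S_-\le C\nu\,(1_{\{|v|\le C\}}+r^{-4}),\qquad S_0\le C\nu r^{-2}.$$
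By Step 1, the beams $j>i$ lie in $\{|v|\lesssim q,\ r\gtrsim1/R\}$. They contribute $S_-\lesssim1$, $S_0\lesssim q^2r^{-2}$ and $S_+\lesssim q^4r^{-4}$. Since $q=R^{-2}$, we obtain along every causal curve in $\mathcal B$
$$\int(1+r^{-1})(S_+\,du+S_-\,dv)\le C\nu',\qquad\frac mr+S_0\le C\nu'.\tag{8.9}$$

By (2.3) and (2.5), this proves the claim for $\kappa$, $\bar\kappa$ and $E$. It also gives $\Theta=1+O(\nu')$ and $r=\frac12(v-u)(1+O(\nu'))$. Next, (2.4) yields
$$dY=\Big[\frac1\kappa+\frac1{\bar\kappa}-\frac{2(v-u)}r\Theta\Big]E_-dV+\frac2{rA}\big(vS_+E_-\,dU-uS_-E_+\,dV\big).$$
The bracket is $O(\nu')$, and $\int E_-dV\le C$. The last term integrates to $O(\nu')$ by (8.9). This proves (8.8), and improves the assumptions when $\delta$ is small.

Since $|u_{i+1}|\lesssim1/R$, the particles of beam $i$ leave $\mathcal B$ through $\{v=|u_i|\}$. There they are outgoing, with $u=Y/E+O(\eta)$. By Step 1, they reach $\mathcal I$ before $u_{i+1}$. The interval $[u_{i+1},0]$ contributes $\lesssim1/R$ to their lead, by (B). Thus
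$$X\text{ and }E\text{ at the exit from }\mathcal B\text{ differ by }O(\nu')\text{ from their values at the entry.}\tag{8.10}$$

The upper bound in (8.3) follows from (8.9). For the lower bound, note that each particle of beam $i$ crosses $\{v=0\}$ inside $\mathcal B$. At the crossing, $|u|E_+=|Y|\asymp1$. Hence $E_+\asymp1/r$, and then $E_-\asymp1/r$ by (2.1). Since $E\asymp1$, this forces $r\asymp E_+\asymp1$. Now (2.7) and (8.7) give $G_i\ge c_0\nu$.

**Step 3: closing the argument.** In $\{r\le1\}$, no particle meets $\Gamma$ outside the regions $\mathcal B$, so $E_\Gamma$ is constant there. Consequently, between the exit of beam $i$ in passage $n-1$ and its entry in passage $n$, the energy $E_\Gamma$ is multiplied by exactly $\lambda_i(n)/\lambda_i(n-1)$.

By (8.6) and (8.10), the two quantities in (8.2) therefore differ from their values in (7.5) by at most
$$C\big(s_i(n-1)+(n+1)\eta\big)\le C\delta+o(1).$$
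This proves (8.2) for small $\delta$.

For the beams, Steps 1 and 2 give $\int\sup E\,d\mathcal N\lesssim q$. For each single beam, $\int\sup(E/r)\,d\mathcal N\le C\delta$, and this improves to $O(\eta)$ if the supremum is taken outside that beam's own regions $\mathcal B$. Together with (8.5), this proves (H). By Lemma 7.1, the amplifier stays in $\{r\ge10\}$ and contributes $O^*(\varepsilon)$ to every quantity in (B).

By (2.7), the integrals in (B) are at most $C\delta N\le N/2$. A cone of constant $u$ meets at most two of the regions $\mathcal B$, so $2m/r\le C\delta$. Between passages, the energy of a particle increases by a factor at most $CP$. Hence (2.8) gives $S_\pm,S_0\le CNP^2\le P^3$. All the bootstrap assumptions are improved, and Proposition 3.1(2) continues the solution.

It remains to prove (8.4). The factor $\lambda_1$ records the change of $E_\Gamma$ in $\{r\ge1\}$. There, beam particles meet $\Gamma$ only while travelling in the opposite direction, so their effect is $\lesssim q$ per passage. Also $E_\Gamma=\hat Ah_0$, and $|\hat A-1|\lesssim q$ at $r=1$. By (7.2)–(7.4), $\log\lambda_1$ increases by $|\log\varkappa|+o(1)$ over each interval $[\tau_k,\tau_{k+1}]$, and varies by $O(1)$ within it. Each such interval contains $O(1/\varepsilon)$ passages. This gives (8.4). ∎

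## 9 The final stage of the instability: formation of a black hole region

Fix $\delta$ so that Proposition 8.1 holds and $C_0\delta\le\frac1{10}$. Set $\sigma\doteq c_0\delta/4$.

### 9.1 The choice of the amplitude

**Lemma 9.1.** *For every $B\ge1$ and all small $\varepsilon$, there is $a\in(0,a_0]$ such that the hypotheses of Proposition 8.1 hold with $U=u_{N+1}(n_*)$, and*
$$B\delta/2\le\nu_{N+1}(n_*)\le2B\delta .$$

*Proof. Step 1: a critical value of $a$.* Order the pairs $(n,i)$ by the times $u_i(n)$. By Proposition 8.1, $s_i(n)$ is defined as soon as all earlier values are at most $2\delta$.

If the earlier values are less than $2\delta$ at some $a$, then $s_i(n)$ is defined near $a$ and continuous at $a$. This follows by induction on the pairs. Indeed, for fixed $\varepsilon$, the proofs of Propositions 7.3 and 8.1 supply the bounds required in Lemma 3.2. The radius is strictly monotone on each leg of $\Gamma$, and the quantities (8.1) are built from ratios of $\kappa$ and $\bar\kappa$ along $\Gamma$.

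Consider the condition that $s_i(n)<\delta$ for all pairs before $(n_*,N+1)$. It is open in $a$ and holds for $a=0$. It fails for $a=a_0$, since otherwise (8.4) would give
$$s_1(n_*)\ge c_0^2\,a_0\,e^{2c_0\varepsilon n_*}\to\infty .$$
Let $a$ be the smallest value at which it fails. By continuity and induction on the pairs, $s_i(n)\le\delta$ for all pairs before $(n_*,N+1)$, with equality for at least one of them.

*Step 2: a recursion for $s_i$.* Write $\Sigma_i(n)\doteq\sum_{n'\le n}G_i(n')$. By (8.1),
$$\nu_{i+1}(n)=(1-\sigma)\,\nu_i(n)\,e^{2\Sigma_i(n)}\quad(i<N),\qquad\nu_{N+1}(n)=B\,\nu_N(n)\,e^{2\Sigma_N(n)}.\tag{9.1}$$
By (8.3), $c_0s_i(n)\le\Sigma_i(n)\le C_0s_i(n)+o(1)$. In particular $1\le e^{2\Sigma_i}\le2$.

Let $s_i\doteq s_i(n_*)$. Sum (9.1) over $n$, and use $\sum_n\nu_i(n)s_i(n)\ge\frac12s_i^2$. For $i<N$ this gives
$$(1-\sigma)\,s_i\,(1+c_0s_i)\le s_{i+1}\le(1-\sigma)\,s_i\,e^{2C_0s_i+o(1)}.\tag{9.2}$$
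If $s_i=\delta$ for some $i<N$, the left inequality gives $s_{i+1}>\delta$, which is impossible. The equality in Step 1 therefore implies
$$s_N=\delta\qquad\text{or}\qquad s_{N+1}(n_*-1)=\delta.\tag{9.3}$$
In the second case, (9.1) gives $s_N(n_*-1)\ge\delta/(2B)$. In both cases
$$s_N\ge\delta'\doteq\min\Big(\frac\sigma{4C_0},\frac\delta{2B}\Big).$$
By the right inequality in (9.2), $s_i<\delta'$ implies $s_{i+1}<s_i$. Hence $s_i\ge\delta'$ for all $i\le N$.

*Step 3: the last passage dominates.* Put $s_i^-\doteq s_i(n_*-1)$ and $\varrho_i\doteq\nu_i(n_*)/s_i^-$. By (8.1) and (8.4), $\nu_i(n)\le c_0^{-2}\nu_i(n_*)$ for all $n\le n_*$. Thus $\varrho_1\ge c_0^2/n_*\ge\varepsilon^2$. Moreover,
$$\sum_{n<n'\le n_*}\nu_i(n)\nu_i(n')\ \ge\ \nu_i(n_*)\,s_i^-+\frac{c_0^2}2\Big((s_i^-)^2-\sum_{n<n_*}\nu_i(n)^2\Big)\ \ge\ \frac{c_0^2}2\,s_i^-s_i .$$
Using (9.1), the lower bound in (8.3), and $e^{-2x}\le1-x$ for $0\le x\le\frac12$, we find for $i<N$
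$$\frac{\varrho_i}{\varrho_{i+1}}=\frac1{s_i^-}\sum_{n<n_*}\nu_i(n)\,e^{-2(\Sigma_i(n_*)-\Sigma_i(n))}\le1-\frac{c_0}{s_i^-}\sum_{n<n'\le n_*}\nu_i(n)\nu_i(n')\le1-\frac{c_0^3\delta'}2 .$$
Since $N/L\to\infty$, it follows that $\varrho_N\to\infty$. Hence $s_N^-\le\delta/\varrho_N\to0$.

This excludes the second case of (9.3). So $s_N=\delta$ and $\nu_N(n_*)=\delta-o(1)$. The lemma follows from (9.1). ∎

### 9.2 Trapped surface formation and completion of the proof of Theorem 1

**Proposition 9.2.** *If $B$ is large, then for the value of $a$ in Lemma 9.1 the development contains a trapped sphere before $\Gamma$ completes passage $n_*$.*

*Proof.* Use the units and the coordinate $v$ of Step 2 in Section 8.2, with $i=N+1$ and $n=n_*$. Write $\nu\doteq\nu_{N+1}(n_*)$ and $u_-\doteq u_{N+1}(n_*)$. By Lemma 9.1, $\nu$ is as large as we wish, and it stays bounded as $\varepsilon\to0$. The constants below do not depend on $B$.

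By Proposition 8.1, the only matter on $\{u=u_-,\ v\le0\}$ is the last beam. It satisfies (8.7), lies in $-K\le v\le-1/K$, and has $E_-\in[\frac1{2K},K]$.

The triangle $\{u\ge u_-,\ v\le-2K\}$ is thus the domain of dependence of trivial data. It belongs to the maximal development and is isometric to a piece of AdS. Along $\{v=-2K\}$, the radius decreases to $0$ from a value $\gtrsim R$. Let $c_1>0$ be a small constant, and define $u_+$ by
$$r(u_+,-2K)=r_0\doteq c_1\nu .$$
Put $\mathcal R\doteq[u_-,u_+]\times[-2K,0]$. Suppose, for a contradiction, that $A\ge0$ on the part of $\mathcal R$ which lies in the development.

The equations for $\kappa=-\Omega^2/(4\partial_ur)$, for $E_-$ and for $\partial_vm$ remain regular where $A=0$. Indeed, $A\,dU=-\partial_ur\,du$, and by (2.1)
$$\frac{S_0}A=\Big\langle\frac{l^2}{4r^2}\Big\rangle,\qquad\frac{S_+}{A^2}=\Big\langle\frac{l^4}{16r^4E_-^2}\Big\rangle .$$
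Since $A\ge0$, both $r$ and $m$ are non-decreasing in $v$. Hence $r\ge r_0$ and $0\le m\le r$. Also $\kappa$ is non-increasing in $u$, so $0\le\partial_vr\le1$. By Proposition 3.1(3) there is no first singular point in $\mathcal R$, and all of $\mathcal R$ lies in the development.

Along any causal curve in $\mathcal R$ we have $A\,dU=-dr+\partial_vr\,dv$. Therefore
$$\int r^{-j}A\,dU\le Cr_0^{1-j}\qquad(j\ge2).$$
Assume by continuity that $\kappa\ge\frac14$ and $E_-\in[\frac1{4K},2K]$. Then $S_0/A\le C\nu r^{-2}$ and $S_+/A^2\le C\nu r^{-4}$. For large $\nu$, it follows that $|\Theta|\le C$. Along a particle, $dV=l^2A\,dU/(4r^2E_-^2)$. Equations (2.3)–(2.4) now bound the total changes in $\mathcal R$:
$$|\Delta v|\le\frac C{r_0},\qquad|\Delta\log E_-|\le\frac C{r_0^2}+\frac{C\nu}{r_0^4},\qquad|\Delta\log\kappa|\le\frac{C\nu}{r_0^4}.$$
All three tend to zero as $\nu\to\infty$. This improves the assumptions, and shows that the whole beam crosses $\{u=u_+\}$ at $v<0$.

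By (2.2) and (8.7),
$$m(u_+,0)\ge\int E_-\,d\mathcal N\ge c_2\nu,$$
where $c_2>0$ does not depend on $c_1$. On the other hand, $r(u_+,0)\le c_1\nu+2K$. Choose $c_1=c_2$ and then $B$ large. At $(u_+,0)$ we get $2m/r\ge\frac32$, so $A\le1+\eta-\frac32<0$. This is a contradiction. ∎

The trapped sphere of Proposition 9.2 has
$$u\le u_0+\pi(n_*+1)\le2\pi T/\varepsilon\le\varepsilon^{-1}L^3 .$$
Together with Proposition 3.1(4), this proves part 2 of Theorem 1. Part 1 was proved in Section 6.2 and part 3 in Section 4. The proof of Theorem 1 is complete. ∎
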